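# Rotational constant mean curvature surfaces in $\mathbb E(\kappa,\tau)$: embedded tori and the isoperimetric problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the period problem in Torralbo's classification of rotational constant mean curvature (CMC) surfaces in Berger spheres, and list the compact embedded ones. This gives the threshold he conjectured for minimal tori. The same argument proves the Käse–Torralbo conjecture on screw motion tubes. We then prove, with no symmetry assumption, that the rotational spheres solve the isoperimetric problem in $\widetilde{\mathrm{SL}}_2(\mathbb R)$ and in every Berger sphere with $4\tau^2/\kappa>0.3051\ldots$.

## 1. Known and new results

Let $\mathbb E(\kappa,\tau)$ be the simply connected homogeneous 3-manifold that fibres over the space form $\mathbb M^2(\kappa)$ with bundle curvature $\tau\ge0$. We assume $\beta:=4\tau^2-\kappa\ne0$. For $\tau>0$ it is a Berger sphere ($\kappa>0$), the Heisenberg group $\mathrm{Nil}_3$ ($\kappa=0$), or $\widetilde{\mathrm{SL}}_2(\mathbb R)$ ($\kappa<0$).

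### Rotational surfaces in Berger spheres

Normalise $\kappa=4$, and let rotations act on $\mathbb S^3\subset\mathbb C^2$ by $(z,w)\mapsto(z,e^{it}w)$.

Torralbo [T, Theorem 1] divided the rotational CMC surfaces into five types. He reduced compactness, and embeddedness of unduloids, to conditions on a period integral, but did not determine when they hold. He conjectured that embedded minimal unduloids exist precisely up to a threshold $\tau_0\approx0.57$.

In the round sphere the period problem was solved by Andrews and Li [AL]. Liu and Ma [LM] recently found embedded nodoids of period zero for $\tau^2<1/2$ and large $H$. They asked for the exact range of parameters, in particular whether it reaches $\tau^2\ge1/2$ or small $H$.

For $H\ge0$, write $H=\cot2\rho$ with $0<\rho\le\pi/4$, and put
$$g(r)=\sin r\sqrt{\sin^2r+\tau^{-2}\cos^2r},$$
$$h(H)=\int_{-\pi/2}^{\pi/2}\frac{\cos\varphi\sqrt{\cos^2\varphi+\tau^{-2}H^2}}{H^2+\cos^2\varphi}\,d\varphi,\qquad 
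\Lambda(H)=\int_{-\pi/2}^{\pi/2}\frac{H\sqrt{H^2+\tau^{-2}\cos^2\varphi}}{H^2+\cos^2\varphi}\,d\varphi .$$
The function $h$ is elementary: it is $-2y(0)$ in the notation of [T, Corollary 1].

**Theorem A.** *Up to the isometries $(z,w)\mapsto(e^{it}z,w)$, the compact connected embedded rotational surfaces of mean curvature $H\geq 0$ in $\mathbb E(4,\tau)$ are exactly the following.*

1. *The Hopf tori $|w|=\sin\rho$ and $|w|=\cos\rho$.*
2. *The rotational sphere, if $h(H)<2\pi$.*
3. *One unduloid with $k$ bulges for each integer $k\ge1$ with $h(H)<2\pi/k<2\pi g(\rho)$.*
4. *One further torus $X_H$, if $H>0$ and $\tau^2<\cos^2\rho/(1+\cos^2\rho)$, subject to the proviso below.*

*For $\tau^2<1/2$, the equation $\Lambda(H)=\pi$ has exactly one positive root $H_0$. The torus $X_H$ is an unduloid with one bulge if $H<H_0$, contains the circle $z=0$ if $H=H_0$, and is a nodoid of period zero if $H>H_0$. A nodoid of period zero exists if and only if $\tau^2<1/2$ and $H>H_0$, and it is then unique.*

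*Proviso: $X_H$ is only immersed, and must be omitted, exactly when $H>H_0$ and its half-width $Y$, given by (5), is at least $\pi$. This never happens if $\tau\ge\sin(\pi/12)$.*

For $H=0$, condition 3 reads $\pi<2\pi/k<\pi\sqrt{1+\tau^{-2}}$. This settles Torralbo's conjecture.

**Corollary.** *An embedded rotational minimal torus other than the Clifford torus exists if and only if $\tau<1/\sqrt3$. It is then unique up to congruence.*

### Screw motion tubes

A *tube* is a CMC surface with $4H^2+\kappa>0$ that is invariant under a screw motion group and has a closed profile curve disjoint from the axes. Käse [K] proved that tubes exist for large $H$ if the group has a non-vertical geodesic orbit. Uniqueness was known for horizontal geodesics, and in $\mathrm{Nil}_3$ for large $H$ (see [KT]). The following is the conjecture stated by Käse and Torralbo [KT, §1].

**Theorem B.** *Suppose a screw motion group of $\mathbb E(\kappa,\tau)$ has a non-vertical geodesic orbit. Then there is $H_*\ge0$ such that an invariant tube of mean curvature $H\geq 0$ exists if and only if $H>H_*$. The tube is unique up to vertical translation.*

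### The isoperimetric problem

Torralbo [T, §5] compared rotational spheres and Hopf tori as isoperimetric candidates. The spheres are known to be the solutions in the following spaces:

- $\mathbb H^2\times\mathbb R$ (Hsiang–Hsiang [HH]);
- Berger spheres with $1/3\le4\tau^2/\kappa<1$ (Torralbo–Urbano [TU]);
- $\mathrm{Nil}_3$ (Espinar–Mira [EM], November 2026).

For very small $4\tau^2/\kappa>0$, Viana [V] showed that the solutions are spheres or tori.

Define $\mu_0\in(0,1)$ by $\mu_0\operatorname{artanh}\mu_0=1$, and let $\alpha_0=1-\mu_0^2=0.3051\ldots$.

**Theorem C.** *If $4\tau^2>\alpha_0\kappa$, the isoperimetric regions of $\mathbb E(\kappa,\tau)$ are exactly the compact regions bounded by rotational CMC spheres. For each volume there is one such region up to isometry.*

The new cases are $\widetilde{\mathrm{SL}}_2(\mathbb R)$ for all $\kappa<0<\tau$, all Berger spheres with $4\tau^2/\kappa>1$, and those with $\alpha_0<4\tau^2/\kappa<1/3$. We do not settle the range $0<4\tau^2/\kappa\le\alpha_0$.

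The proof uses a test function from [TU]. Its use in positive genus, the integral formula (7), and the Cauchy–Schwarz step in Section 4 are adapted from [EM]. The argument of [EM] also relies on the Heisenberg dilations, which do not exist for $\kappa\neq0$. We replace them by a maximum principle for the isoperimetric profile, in the spirit of Bavard and Pansu [BP].

## 2. The period is an integral over a disc

Let $\operatorname{sn}''=-\kappa\operatorname{sn}$ with $\operatorname{sn}(0)=0$ and $\operatorname{sn}'(0)=1$. Put $\operatorname{tn}=\operatorname{sn}/\operatorname{sn}'$ and $u=\int_0^r\operatorname{sn}$. Let $r$ be the distance in $\mathbb M^2(\kappa)$ from a point $o$. The *poles* are $o$ and, if $\kappa>0$, its antipode $o^*$. Away from the fibres over the poles, the metric is
$$dr^2+\operatorname{sn}^2r\,d\theta^2+(d\zeta-2\tau u\,d\theta)^2 .$$
The screw motions of pitch $p$ are generated by $\partial_\theta+p\,\partial_\zeta$. The length $G=G(u)$ of this field satisfies
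$$G^2=\beta u^2+2(1-2p\tau)u+p^2,\qquad G''=-\frac{1-4p\tau+\kappa p^2}{G^3}.\tag{1}$$

By [K] and [KT, §2.2], an invariant surface has mean curvature $H$ exactly when its profile $(r,\zeta)$, suitably parametrised, solves
$$\dot r=\cos\sigma,\qquad \dot\zeta=\frac{G\sin\sigma}{\operatorname{sn}r},\qquad \dot\sigma+\frac{\operatorname{sn}'r}{\operatorname{sn}r}\sin\sigma=2H .\tag{2}$$
For rotations in Berger spheres, see also [LM, Proposition 3.1]. The energy $E=\operatorname{sn}r\sin\sigma-2Hu$ is constant.

Define $\varphi$ by $\dot\varphi=\sin\sigma/\operatorname{sn}r$. Then (2) says that $(r,\varphi)$ are the polar coordinates of a unit speed curve of geodesic curvature $2H$ in $\mathbb M^2(\kappa)$, and that $d\zeta=G\,d\varphi$.

Suppose $H\ge0$ and $4H^2+\kappa>0$. This curve is then the positively oriented boundary of a disc $D=D(\rho,d)$. Here the radius $\rho$ satisfies $\operatorname{sn}'\rho=2H\operatorname{sn}\rho$, and $d$ is the distance from $o$ to the centre. The area form is $du\wedge d\varphi$. So if $\partial D$ avoids the poles, Stokes' theorem gives the period of $\zeta$:
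$$\oint_{\partial D}G\,d\varphi=\int_DG'(u)\,dA+2\pi G(o)\mathbf 1_{o\in D}-2\pi G(o^*)\mathbf 1_{o^*\in D}.\tag{3}$$
By (1), $G'$ is monotone. It is locally integrable because $G$ is continuous.

**Lemma 1.** *Let $\omega$ be a locally integrable function on $\mathbb M^2(\kappa)$ that is a strictly increasing function of $r$.*

*(i) For fixed $\rho$, the integral $\int_{D(\rho,d)}\omega$ is continuous and strictly increasing in $d$.*

*(ii) The mean of $\omega$ over $D(\rho,\rho)$ is continuous and strictly increasing in $\rho$, where $\rho<\pi/(2\sqrt\kappa)$ if $\kappa>0$.*

*Proof.* Continuity follows from dominated convergence.

(i) Let $d_1<d_2$, and put $D_j=D(\rho,d_j)$. Reflection in the perpendicular bisector of the two centres maps $D_2\setminus D_1$ onto $D_1\setminus D_2$. The point $o$ lies strictly on the side of the first centre, while $D_2\setminus D_1$ lies on the other side. So the reflection moves each point of $D_2\setminus D_1$ strictly closer to $o$.

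(ii) The disc is $\{\operatorname{tn}(r/2)<\operatorname{tn}\rho\cos\varphi\}$. The probability density $m_\rho$ of $r$ on it is therefore proportional to $\psi_\rho(r)\operatorname{sn}r$, where $\cos\psi_\rho=\operatorname{tn}(r/2)/\operatorname{tn}\rho$ and $0<r<2\rho$. We have
$$\frac{d\log\psi_\rho}{d\log\operatorname{tn}(r/2)}=-\frac{\cot\psi_\rho}{\psi_\rho}.$$
If $\rho_1<\rho_2$, then $\psi_{\rho_1}<\psi_{\rho_2}<\pi/2$. Hence $m_{\rho_1}/m_{\rho_2}$ decreases strictly until it vanishes. So $m_{\rho_2}-m_{\rho_1}$ changes sign once, from negative to positive, at some $r_*$. It follows that
$$\int\omega\,(m_{\rho_2}-m_{\rho_1})\,dr=\int(\omega-\omega(r_*))(m_{\rho_2}-m_{\rho_1})\,dr>0.\qquad\square$$

**Proof of Theorem B.** An orbit of a Killing field is a geodesic exactly where the length of the field is critical. So $G'(u_*)=0$ at some interior value $u_*$. Since $\beta\ne0$, $G$ is not constant. By (1), $G'$ is then strictly monotone and changes sign at $u_*$. Choose the sign so that $\omega=\pm G'$ is increasing.

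If $D$ contains a pole, then $\varphi$ is strictly monotone along $\partial D$ and the period is nonzero. So by (3), tubes correspond to discs whose closure contains no pole and which satisfy $\int_D\omega=0$. By Lemma 1(i), there is at most one such $d$ for each $\rho$. This proves uniqueness.

If $\kappa>0$, such a $d$ exists exactly when $\int_D\omega$ is negative for the disc with $o\in\partial D$ and positive for the disc with $o^*\in\partial D$. If $\kappa\le0$, only the first condition is needed, since the integral is positive for large $d$.

Each condition holds for small $\rho$. By Lemma 1(ii), applied to $\omega$ at $o$ and to $-\omega$ at $o^*$, each holds precisely on an open initial interval of radii. Since $H$ decreases strictly with $\rho$, the theorem follows. $\square$

## 3. Proof of Theorem A

Take $\kappa=4$ and $p=0$. Put $\zeta=\tau y$ and $(z,w)=(\cos r\,e^{iy},\sin r\,e^{i(y-\theta)})$. Then $G=\tau g(r)$, so
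$$dy=g(r)\,d\varphi,\qquad g(0)=0,\quad g(\pi/2)=1 .$$
The orbit space is the disc $|z|\le1$. Its boundary is the rotation axis, and its centre is a regular orbit. A surface is embedded exactly when its profile in this disc is embedded.

For fixed $H$, the number $d\in[0,\pi/2]$ determines the profile up to translation in $y$. It is related to Torralbo's energy by $E=(\cos2d-\cos2\rho)/(2\sin2\rho)$. If $H=0$, then $d$ and $\pi/2-d$ give the same surface with opposite orientations, and we take $d\le\pi/4$.

Define
$$\Theta(d)=\frac1\tau\int_{D(\rho,d)}G'(u)\,dA .$$
Since $G''=-G^{-3}<0$, Lemma 1(i) shows that **$\Theta$ is continuous and strictly decreasing on $[0,\pi/2]$**.

The circle through $o$ is $H\tan r=\cos\varphi$, and the circle through $o^*$ is $H\cot r=\cos\varphi$. Integrating first in $u$ gives
$$\Theta(0)=2\pi g(\rho),\quad \Theta(\rho)=h(H)>0,\quad \Theta(\tfrac\pi2-\rho)=\pi-\Lambda(H),\quad \Theta(\tfrac\pi2)=2\pi\bigl(1-g(\tfrac\pi2-\rho)\bigr).\tag{4}$$

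We now go through the values of $d$. Cases (d)–(f) occur only for $H>0$.

**(a) $d=0$ or $d=\pi/2$.** Here $r$ is constant, and we obtain the Hopf tori.

**(b) $d=\rho$.** This is the only case that meets the axis, and it gives the sphere. The angle $y$ varies by $h(H)$ along the profile. The sphere is embedded exactly when $h(H)<2\pi$ [T, Corollary 1].

**(c) $0<d<\rho$.** Here $y$ is strictly monotone, and $r$ is a periodic function of $y$ with one maximum per period. By (3), the period is $\Theta(d)$. The profile is closed and simple exactly when $\Theta(d)=2\pi/k$ for an integer $k\ge1$. Monotonicity and (4) give item 3.

**(d) $\pi/2-\rho<d<\pi/2$.** As in (c), the surface is an unduloid. By (3) and (4), its period has absolute value $2\pi-\Theta(d)>\pi+\Lambda(H)>\pi$. So only $k=1$ is possible, and the profile is closed and simple exactly when $\Theta(d)=0$.

**(e) $d=\pi/2-\rho$.** The profile consists of symmetric loops from $z=0$ to $z=0$. On each loop, $y$ varies monotonically by $\Lambda(H)$. An embedded profile must be a single loop that closes smoothly, which forces $\Lambda\in\pi+2\pi\mathbb Z$. If $\Lambda\ge3\pi$, two symmetric points of the loop have angles differing by $2\pi$, so they coincide.

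If $\Lambda=\pi$, the loop is simple and its end tangents agree. It closes smoothly, because the CMC equation is a regular second order equation for curves in $|z|<1$. By (4), the condition is again $\Theta(d)=0$.

**(f) $\rho<d<\pi/2-\rho$.** These are the nodoids, and their period is $\Theta=\Theta(d)$. Along half of $\partial D$, the coordinate $r$ increases from $d-\rho$ to $d+\rho$. Meanwhile $\operatorname{sn}r\sin\sigma=E+2Hu$ changes sign once, from negative to positive. So this half of the profile is a graph $y(r)$ that starts at $0$, decreases, and then increases to $\Theta/2$. The whole profile is the union of the graphs $\pm y(r)+n\Theta$ for $n\in\mathbb Z$.

If $\Theta>0$, the graphs of $y$ and $-y$ cross transversally. If $\Theta<0$, the graphs of $y$ and $\Theta-y$ do. If $\Theta=0$, the profile is the closed curve formed by $\pm y(r)$. It is simple modulo $2\pi$ exactly when
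$$Y:=\max|y|=\frac14\oint_{\partial D}g\,|d\varphi|\tag{5}$$
is less than $\pi$.

The range of $\varphi$ on $\overline D$ has length less than $\pi$, so $Y<\frac\pi2\max g$. Maximising the quadratic polynomial $g^2$ in $\sin^2r$ gives
$$\max g=\frac1{2\tau\sqrt{1-\tau^2}}\ \text{ if }\tau^2\le\tfrac12,\qquad \max g=1\ \text{ if }\tau^2\ge\tfrac12 .\tag{6}$$
Hence $\max g\le2$ and $Y<\pi$ whenever $\tau\ge\sin(\pi/12)$.

**Conclusion.** Cases (d)–(f) all require a zero of $\Theta$ in $(\rho,\pi/2)$. There is at most one. By (4), there is one exactly when $g(\pi/2-\rho)>1$, which is equivalent to $\tau^2<\cos^2\rho/(1+\cos^2\rho)$. This zero defines $X_H$. It falls under (d), (e) or (f) according as $\Theta(\pi/2-\rho)=\pi-\Lambda(H)$ is positive, zero or negative.

By Lemma 1(ii) at $o^*$, the mean of $G'$ over $D(\rho,\pi/2-\rho)$ increases strictly with $\rho$. As $\rho\to0$ it tends to $G'(o^*)=(2\tau^2-1)/\tau$. It is positive for $\rho$ near $\pi/4$, because $\Lambda(H)\to0$ as $H\to0$.

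So if $\tau^2\ge1/2$, then $\pi-\Lambda(H)>0$ for every $H$. If $\tau^2<1/2$, then $\pi-\Lambda(H)$ has exactly one positive zero $H_0$, and is negative exactly for $H>H_0$. This proves the remaining assertions. $\square$

## 4. An index estimate in positive genus

Let $\Sigma$ be a closed connected oriented surface in $\mathbb E(\kappa,\tau)$ with constant mean curvature $H$, unit normal $N$, shape operator $S$ and area $A$. Its index form is
$$Q(f)=\int_\Sigma\bigl(|\nabla f|^2-Pf^2\bigr),\qquad P=|S|^2+\operatorname{Ric}(N).$$
From now on, put
$$c=4H^2+\kappa,\qquad \lambda=\tfrac12\ \text{ if }\beta>0,\qquad\lambda=1\ \text{ if }\beta<0 .$$
When $c>0$, also put $\mu=\sqrt{|\beta|/c}$.

**Proposition 2.** *If $c>0$ and $\Sigma$ has positive genus, there is a smooth function $f>0$ with*
$$Q(f)\le-\frac{\lambda c}{A}\Bigl(\int_\Sigma f\Bigr)^2 .$$

*Proof.* Write the vertical unit Killing field as $T+\nu N$ with $T$ tangent. Let $J$ be rotation by $\pi/2$ in $T\Sigma$. Put $B=S-\tau J$ and $\delta=\det B=\det S+\tau^2$. Daniel's compatibility equations [D, §3] give
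$$\nabla_XT=\nu BX,\qquad d\nu(X)=-\langle BX,T\rangle,\qquad K=\delta-\beta\nu^2 .$$
Since $\operatorname{Ric}(N)=\kappa-2\tau^2+\beta\nu^2$, we have $P=c+\beta\nu^2-2\delta$. As the normal component of a Killing field, $\nu$ satisfies $\Delta\nu=-P\nu$.

Set $Z=HT+\tau JT$ and $W=\nabla\nu+2Z=(2H-B)T$. Since $\operatorname{div}T=2H\nu$ and $\operatorname{div}JT=2\tau\nu$,
$$\operatorname{div}Z=\tfrac12(c+\beta)\nu,\qquad |Z|^2\le\tfrac14(c+\beta),\qquad \operatorname{div}W=\bigl(2\delta+\beta(1-\nu^2)\bigr)\nu .$$
The Cayley–Hamilton theorem gives $\langle\nabla\nu,W\rangle=-\delta(1-\nu^2)$.

Let $F$ be smooth and odd on $[-1,1]$, and put $\Gamma(\nu)=F(\nu)-F(1)\nu$. Then $\Gamma/(1-\nu^2)$ is smooth, and
$$\operatorname{div}\Bigl(\frac{\Gamma(\nu)}{1-\nu^2}W\Bigr)=\beta\nu\Gamma(\nu)-\delta\,\Gamma'(\nu).$$
Integrating and using Gauss–Bonnet gives $\int\delta F'=\beta\int\nu F+2\pi\chi F(1)$, where $\chi=\chi(\Sigma)\le0$. Therefore
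$$\int_\Sigma PF'(\nu)=\int_\Sigma\bigl[(c+\beta\nu^2)F'(\nu)-2\beta\nu F(\nu)\bigr]-4\pi\chi F(1).\tag{7}$$

**The case $\beta<0$.** Take $F(\nu)=\nu$ in (7). Then $-Q(1)=\int(c-\beta\nu^2)-4\pi\chi\ge cA$, so $f=1$ works.

**The case $\beta>0$.** Put
$$s=\mu\nu,\qquad \vartheta=\arctan s,\qquad f=1+s\vartheta\ge1 .$$
The odd function $F=(s+(1+s^2)\vartheta)/(2\mu)$ satisfies $dF/d\nu=f$ and $F(1)>0$. For this $F$, the bracket in (7) is identically $c$. Hence
$$\int_\Sigma Pf\ge cA.\tag{8}$$

Direct differentiation in $s$ shows that $(f\vartheta)_s=f_s^2+\vartheta_s^2$. Since $\Delta s=-Ps$,
$$\int\bigl(|\nabla f|^2+|\nabla\vartheta|^2\bigr)=\int\langle\nabla(f\vartheta),\nabla s\rangle=\int Pf(f-1).$$
That is,
$$-Q(f)=\int_\Sigma Pf+\int_\Sigma|\nabla\vartheta|^2.\tag{9}$$

Finally, $\int\operatorname{div}(\vartheta Z)=0$ and $\nu\vartheta\ge0$ give
$$\int|\nabla\vartheta|\ge\sqrt{c+\beta}\int\nu\vartheta\ge\sqrt\beta\int\nu\vartheta=\sqrt c\,\Bigl(\int f-A\Bigr)\ge0 .$$
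Combining this with (8), (9) and Cauchy–Schwarz,
$$-Q(f)\ge\frac cA\Bigl[A^2+\Bigl(\int f-A\Bigr)^2\Bigr]\ge\frac c{2A}\Bigl(\int f\Bigr)^2.\qquad\square$$

## 5. Proof of Theorem C

Let $M=\mathbb E(\kappa,\tau)$ with $4\tau^2>\alpha_0\kappa$. Let $|M|\le\infty$ be its volume, and let $I(V)$ be the least boundary area of a region of volume $V$. We use three known facts.

- For each $V\in(0,|M|)$ an isoperimetric region exists, and $I$ is continuous. Every such region is compact, with smooth boundary of constant mean curvature. On that boundary $Q(f)\ge0$ whenever $\int f=0$. These facts are standard for homogeneous 3-manifolds; see [R].
- Every immersed CMC sphere in $M$ is congruent to a rotational sphere $\mathcal S_H$. These spheres exist exactly when $c>0$ [AR].
- By [T, Proposition 2], the area of $\mathcal S_H$ is
$$\mathcal A(c)=\frac{8\pi}c\Bigl(1+\frac{1+\mu^2}\mu\arctan\mu\Bigr)\quad(\beta>0),\qquad \mathcal A(c)=\frac{8\pi}c\Bigl(1+\frac{1-\mu^2}\mu\operatorname{artanh}\mu\Bigr)\quad(\beta<0).$$

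### A maximum principle

**Lemma 3.** *Let $\Phi>0$ be a $C^2$ function near $V_0\in(0,|M|)$ such that*
$$\Phi'^2+\kappa>0,\qquad \Phi\,\Phi''>-\lambda(\Phi'^2+\kappa).\tag{10}$$
*Suppose $I-\Phi$ has a local minimum at $V_0$ and $I(V_0)\le\Phi(V_0)$. Then every isoperimetric region of volume $V_0$ is bounded by a single rotational sphere.*

*Proof.* Let $\Sigma$ be the boundary of such a region, with inner mean curvature $H$. Deform $\Sigma$ with outward normal speed $f>0$, and let $A(V)$ be the area as a function of the enclosed volume. The first and second variation formulas give
$$A'(V_0)=2H,\qquad A''(V_0)=Q(f)\Big/\Bigl(\int f\Bigr)^2 .$$
Since $A\ge I$ with equality at $V_0$, the function $A-\Phi$ has a local minimum at $V_0$. So $2H=\Phi'(V_0)$, which gives $c>0$, and $A''(V_0)\ge\Phi''(V_0)$.

Each component of $\Sigma$ carries a positive function with $Q<0$. In positive genus this follows from Proposition 2. On a rotational sphere, the Jacobi function $\nu$ changes sign, so the first eigenfunction of $\Delta+P$ has $Q<0$. If there were two components, a combination of these functions would have mean zero and $Q<0$. So $\Sigma$ is connected.

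If $\Sigma$ had positive genus, the function $f$ of Proposition 2 would give
$$\Phi''(V_0)\le A''(V_0)\le-\frac{\lambda c}{I(V_0)}\le-\frac{\lambda c}{\Phi(V_0)},$$
contradicting (10). So $\Sigma$ is a sphere, and it is rotational by [AR]. $\square$

### The profile of the spheres satisfies (10)

For $\kappa\le0$, the spheres $\mathcal S_H$ are embedded bigraphs. For $\kappa>0$, rescale to $\kappa=4$. Then $\tau^2>\alpha_0$ and (6) give $h(H)\le\pi\max g<2\pi$, so the spheres are embedded in this case too.

We claim that
$$\frac d{dc}\bigl(c^{1/(2\lambda)}\mathcal A\bigr)<0,\qquad\text{that is,}\qquad \mathcal A<-2\lambda c\,\mathcal A'.\tag{11}$$
Since $d\mu/dc<0$, it suffices to show that the derivative in $\mu$ is positive. If $\beta>0$,
$$\frac d{d\mu}(c\mathcal A)=8\pi\Bigl(\arctan\mu+\frac{\mu-\arctan\mu}{\mu^2}\Bigr)>0 .$$
If $\beta<0$, then $\mu^2\le1-4\tau^2/\kappa<\mu_0^2$, and so
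$$\frac d{d\mu}(\sqrt c\,\mathcal A)=\frac{16\pi}{\sqrt{|\beta|}}\,(1-\mu\operatorname{artanh}\mu)>0 .$$
This proves (11). In particular $\mathcal A'<0$.

For $H>0$, let $V(H)$ be the volume of the ball bounded by $\mathcal S_H$ on its mean convex side. The first variation formula $d\mathcal A=2H\,dV$ gives
$$dV/dH=4\mathcal A'(4H^2+\kappa)<0.\tag{12}$$
As $H\to\infty$, the ball shrinks to a point.

If $\kappa\le0$, then $\mathcal A\to\infty$ as $c\to0$, and hence $V\to\infty$. If $\kappa>0$, then $V\to|M|/2$ as $H\to0$ [T, §5]. In that case we include the complementary balls by setting $V(-H)=|M|-V(H)$, and (12) then holds for all real $H$.

In both cases, each volume in $(0,|M|)$ is enclosed by exactly one of these balls. Its boundary area $I_0(V)$ is a smooth function, with
$$I_0'=2H,\qquad I_0''=\frac1{2\mathcal A'(c)} .$$
By (11), $I_0$ satisfies (10). Also $0\le I\le I_0$. The function $I_0$ tends to $0$ as $V\to0$, and as $V\to|M|$ if $M$ is compact.

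### In the noncompact case, arbitrarily large spheres are isoperimetric

Let $\kappa=-m^2$ with $m\ge0$, so that $\lambda=1/2$. We first show that, for some $\varepsilon>0$ and all large $V$,
$$I(V)\ge\varepsilon V^{3/4}\quad(m=0),\qquad I(V)\ge mV+\varepsilon V^{1/3}\quad(m>0).\tag{13}$$
The first bound is Pansu's inequality [P].

For the second, let $\Omega$ be a compact smooth region of volume $V$, with boundary $\Sigma$ of area $A$. Let $b$ be the area of its projection to $\mathbb M^2(\kappa)$. The fibres are lines, and the projection restricted to $\Sigma$ has Jacobian $|\nu|$. So $\int_\Sigma|\nu|\ge2b$.

Let $\ell(x)$ be the length of the part of the fibre over $x$ that lies in $\Omega$, so that $\int\ell=V$. Let $X$ be a vector field on the base with $|X|\le1$. Its horizontal lift has the same divergence, and therefore
$$\int\ell\operatorname{div}X\le\int_\Sigma\sqrt{1-\nu^2}.$$
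Thus the total variation of $\ell$ is at most $\int_\Sigma\sqrt{1-\nu^2}$.

For $t>0$, the set $\{\ell>t\}$ has some area $a\le b$. By the hyperbolic isoperimetric inequality, its perimeter is at least $\sqrt{m^2a^2+4\pi a}\ge a\sqrt{m^2+4\pi/b}$. The coarea formula now gives $\int_\Sigma\sqrt{1-\nu^2}\ge V\sqrt{m^2+4\pi/b}$. Hence
$$A^2\ge\Bigl(\int_\Sigma\sqrt{1-\nu^2}\Bigr)^2+\Bigl(\int_\Sigma|\nu|\Bigr)^2\ge m^2V^2+\frac{4\pi V^2}b+4b^2\ge m^2V^2+4V^{4/3}.$$
This proves (13).

Now fix any $V_*>0$. On $[V_*,\infty)$, solve
$$\Phi'=\sqrt{m^2+C\,\Phi^{-3/4}},\qquad\Phi(V_*)=I(V_*),$$
with $C>0$ so large that $\Phi(V_*+1)>I(V_*+1)$. Then $\Phi\Phi''=-\frac38(\Phi'^2+\kappa)$, so (10) holds.

If $m=0$, then $\Phi=O(V^{8/11})$. If $m>0$, then $\Phi'-m=O(V^{-3/4})$, so $\Phi=mV+O(V^{1/4})$. In both cases (13) gives $I-\Phi\to+\infty$. Therefore $I-\Phi$ attains a negative minimum at some $V_1>V_*$. By Lemma 3, a rotational sphere is isoperimetric at that volume, so $I(V_1)=I_0(V_1)$.

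### Conclusion

If $M$ is compact, let $V_1=|M|$. Otherwise let $V_1$ be one of the arbitrarily large volumes just found.

The function $I-I_0$ is continuous and nonpositive on $[0,V_1]$, and vanishes at both ends. So it attains its minimum at an interior point. At that point Lemma 3, with $\Phi=I_0$, shows that a rotational sphere is isoperimetric. The minimum is therefore $0$, and $I=I_0$ on $[0,V_1]$.

Every point of $(0,V_1)$ is now a minimum point of $I-I_0$. By Lemma 3 again, every isoperimetric region of such a volume is bounded by a rotational sphere. Uniqueness for each volume follows from (12). $\square$
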